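\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\cP{\mathcal P}
\def\fm{\mathfrak m}
\def\sm{\mathsf m}
\def\sn{\mathsf n}
\def\sym{\operatorname{sym}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\title[Optimal exponents in Gel'fand's inverse problem]{Optimal stability exponents in Gel'fand's inverse interior spectral problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R30, 58J50, 35B60}

\begin{document}

\begin{abstract}
Suppose that the first $J$ eigenvalues of $-\Delta_g+q$ on a closed $n$-manifold, and the corresponding eigenfunctions on an open subset, are known with error $\delta$. Put $\mu=\min\{J^{1/n},|\log\delta|\}$. We assume bounds on the diameter, the injectivity radius, $s-2$ derivatives of the Ricci curvature and $l\ge1$ derivatives of $q$, where $l+1\le s\le l+3$. We show that the metric is determined with error $\mu^{-s+\e}$ and the potential with error $\mu^{-l+\e}$, for every $\e>0$, and that neither exponent can be increased. This replaces the double-logarithmic estimate of J.~Lu by a logarithmic one with the optimal exponent, and answers Lu's question on bounded Ricci curvature.
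\end{abstract}

\maketitle

\section{Introduction}

Gel'fand \cite{Ge} asked whether a Schr\"odinger operator can be recovered from its eigenvalues and the traces of its eigenfunctions. On an unknown Riemannian manifold, uniqueness follows from the Boundary Control method \cite{B87,BK} and Tataru's unique continuation theorem \cite{T95}. This paper concerns the interior version of the problem, in which the manifold is closed and the eigenfunctions are observed on an open subset \cite{KrKL}.

The solution depends continuously on the data under bounds on the Ricci curvature, diameter and injectivity radius \cite{AKKLT}. Honda and Lu \cite{HL} recently obtained continuity with a volume bound in place of the last one. These results give no rate. H\"older rates are available under hypotheses on the geodesics, as in \cite{SU}. Without such hypotheses the published rates are double-logarithmic: see \cite{BKL,BILL} for $q=0$, and Lu \cite{Lu} for unknown $q$. Lu's theorem, which is the closest to ours, assumes bounds on the curvature tensor and its first two derivatives, and \cite{Lu} asks whether a Ricci bound would suffice. One logarithm reflects the ill-posedness of unique continuation \cite{LL}. The other comes from the growth of the constants near the light cone, studied in \cite{FO}. Exponential instability is known for related problems \cite{Man,KRS,BLOS}.

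Our aim is to find the correct power of the logarithm. For integers $n,s\ge2$, let $\M_s=\M_s(n,D,K,i_0)$ consist of the connected closed smooth Riemannian $n$-manifolds with
\[
\operatorname{diam}(M)\le D,\qquad \operatorname{inj}(M)\ge i_0,\qquad |\nabla^j\mathrm{Ric}|\le K\quad(0\le j\le s-2).
\]
Potentials are real and smooth, and for an integer $l\ge 1$ they satisfy
\begin{equation}\label{qbound}
|\nabla^jq|\le C_0\qquad(0\le j\le l).
\end{equation}

\begin{definition}
Let $P_i=-\Delta_{g_i}+q_i$ on $M_i$, $i=1,2$. Let open subsets of $M_1$ and $M_2$ be identified by a Riemannian isometry, and call both $U$. The spectral data are \emph{$(J,\delta)$-close} on $U$ if there are real orthonormal eigenbases $\{\phi^i_j\}$, with eigenvalues $\lambda^i_1<\lambda^i_2\le\cdots$, such that
\[
|\lambda^1_j-\lambda^2_j|\le\delta,\qquad \|\phi^1_j-\phi^2_j\|_{L^2(U)}\le\delta\qquad(j\le J).
\]
They are \emph{strongly $\delta$-close} if this holds for $J=1/\delta$ with the norm of $C^{0,1}(U)$. The latter is the notion used in \cite{Lu}.
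\end{definition}

\begin{main}\label{T1}
Let $l\ge1$, $l+1\le s\le l+3$ and $\e>0$. There is $\mu_0=\mu_0(n,s,l,D,K,i_0,r_0,C_0,\e)$ with the following property. Let $(M_i,g_i)\in\M_s$, let $q_i$ satisfy \eqref{qbound}, and let $U$ contain a ball of radius $r_0$. If the spectral data are $(J,\delta)$-close on $U$ and
\[
\mu:=\min\{J^{1/n},\log(1/\delta)\}\ge\mu_0,
\]
then there is a diffeomorphism $\Psi:M_1\to M_2$ such that
\[
|\Psi^*g_2-g_1|_{g_1}\le\mu^{-s+\e},\qquad |q_1-q_2\circ\Psi|\le\mu^{-l+\e}\qquad\text{on }M_1.
\]
\end{main}

For exact but finite data, the errors are thus the powers $J^{-s/n+\e}$ and $J^{-l/n+\e}$ of the number of eigenpairs. Write $d_L$ for the Lipschitz distance, and call a map an $\omega$-isometry if it distorts distances by at most $\omega$ and has $\omega$-dense image.

\begin{maincor}\label{C2}
Let the manifolds have bounded Ricci curvature and diameter, and injectivity radius bounded below. Let the potentials be bounded in $C^{0,1}$. If the data are strongly $\delta$-close and $\delta<\delta_0(\e)$, then
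\[
d_L(M_1,M_2)\le|\log\delta|^{-2+\e},\qquad \|q_1-q_2\circ\Psi\|_{L^\infty}\le|\log\delta|^{-1+\e},
\]
where $\Psi$ is a diffeomorphism and a $|\log\delta|^{-2+\e}$-isometry. In the class of \cite{Lu}, one can replace $-2+\e$ by $-4+\e$.
\end{maincor}

The rate in \cite[Theorem 2]{Lu} is $(\log|\log\delta|)^{-c}$. Our second theorem shows that the exponents above are the right ones.

\begin{main}\label{T3}
For all $n,s\ge2$ and $l\ge1$, the constants $D,K,i_0,r_0,C_0$ can be chosen so that the following hold.
\begin{enumerate}
\item There are $(M,g)\in\M_s$ and $U\subset M$ with the following property. For each $\e>0$ there are arbitrarily small $\delta$ and potentials $q_1,q_2$ satisfying \eqref{qbound}, with strongly $\delta$-close data, such that every $\omega$-isometry $\Psi$ of $M$ with $\|q_1-q_2\circ\Psi\|_{L^\infty}\le\omega$ has $\omega\ge|\log\delta|^{-l-\e}$.
\item There is $c>0$ such that, for all large integers $m$, two tori in $\M_s$ with potentials satisfying \eqref{qbound} have $(cm^n,e^{-cm})$-close data and Lipschitz distance at least $cm^{-s}$.
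\end{enumerate}
\end{main}

The examples have $s-2$ bounded derivatives of the full curvature tensor. Hence the best modulus in \cite[Theorem 2]{Lu} is $|\log\delta|^{-1+o(1)}$, both in the class considered there and in the Ricci class. In particular, H\"older stability fails even though $1/\delta$ eigenpairs are given.

\smallskip
We outline the proofs. Section \ref{sec-uc} transmutes a wave into a solution of a Klein--Gordon equation with a large, time-dependent, negative mass term. An energy identity then gives unique continuation to within distance $\mu^{-1+\e}$ of the light cone. Transmutation is a classical device \cite{GL}, and the indefinite energy is in the spirit of logarithmic convexity \cite{AN}.

In Section \ref{sec-kernel} we apply this to the operator sending $\phi^1_j$ to $\phi^2_j$, and find that its kernel is concentrated near a graph. This is a quantitative form of the basic principle of the Boundary Control method. As in Gel'fand--Levitan theory \cite{GL}, the kernel solves an ultrahyperbolic equation. In Section \ref{sec-moments} its moments, taken about the midpoint of the two variables, yield the metric and the potential to one order after another.

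The examples in Section \ref{sec-inst} use oscillating perturbations, as in \cite{Man}. The main task there is to hide the perturbation from eigenfunctions of exponentially large frequency.

\smallskip
Theorem \ref{T1} is a stability estimate, and we give no reconstruction algorithm. Two points are left open.

\smallskip
\noindent\textbf{Question.} \emph{Does Theorem \ref{T1} hold with $\e=0$, up to constants? Is the exponent $s$ for the metric alone still optimal when $J=1/\delta$?}

\section{Preliminaries}\label{sec-pre}

Constants $C,c>0$ depend only on the parameters in Theorem \ref{T1}, and $\mu$ is always large. We may assume that $J=\lfloor\mu^n\rfloor$, $\delta=e^{-\mu}$, $r_0\le i_0$ and $B(p,r_0)\subset U$. After adding a constant to both potentials, we may also assume $q\ge1$. Put $r_1=r_0/8$. The distances of $M_1$ and $M_2$ agree on $B(p,2r_1)$.

Fix $\alpha<1$. By \cite{A90,HH}, each point of $M\in\M_s$ is the centre of a harmonic chart of a fixed radius, which we take smaller than $r_1$. In these charts the metric is uniformly elliptic and bounded in $C^{s-1,\alpha}$, and the transition maps are bounded in $C^{s,\alpha}$. The Ricci equation also bounds the metric in the Zygmund class $C^2_*$ \cite{AKKLT}, so its first derivatives have modulus of continuity $Ct\log(1/t)$. The heat kernel bounds \cite{Dav}, elliptic regularity and Harnack's inequality give
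\begin{equation}\label{spec}
cj^{2/n}\le\lambda_j\le Cj^{2/n},\quad \sum_{i\le j}\phi_i^2\le Cj,\quad \|\phi_j\|_{C^{1,1/2}}\le C\lambda_j^C,\quad c\le|\phi_1|\le C.
\end{equation}
We may take $\phi^1_1,\phi^2_1>0$.

A function of the form $F(\omega)=\int_0^T\cos(\tau\omega)\,d\nu(\tau)$, with $\nu$ a finite measure, is said to have \emph{type} $T$. Types add under multiplication. By finite speed of propagation, $F(\sqrt P)$ enlarges supports by at most $T$.

\begin{lemma}\label{smooth}
Let $\beta=C\sqrt{\log\mu}$ with $C$ large. There is a smooth metric $\tilde g$ with
\[
(1-\mu^{-10})g\le\tilde g\le g,\quad |\nabla\tilde g|\le\mu^{-10},\quad |\mathrm{Sec}(\tilde g)|\le\beta^2,\quad \operatorname{inj}(\tilde g)\ge c/\beta .
\]
\end{lemma}

\begin{proof}
Cover $M$ by boundedly many harmonic charts and mollify $g$ at scale $\mu^{-11}$ in each. The resulting metrics are $C\mu^{-11}\log\mu$-close to $g$ in $C^1$ and have curvature at most $C\log\mu$. Glue them by a partition of unity bounded in $C^2$. The covariant curvature tensor is linear in the second derivatives of the metric, so the glued metric also has curvature at most $C\log\mu$. Multiply it by $1-\mu^{-10}/2$. Balls of radius $1/\beta$ have volume at least $c\beta^{-n}$, so the last bound follows from \cite{CGT}.
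\end{proof}

The point of this lemma is that $e^{C\beta}=\mu^{o(1)}$.

\section{Unique continuation up to the light cone}\label{sec-uc}

Put $T_0=D+1$ and
\[
V(t)=c_1^2\mu^2e^{-A_0\beta(T_0-t)},\qquad \kappa=V(0)^{1/2}=\mu^{1-o(1)}.
\]
The large constant $A_0$ is fixed below. We take $c_1\le1/(4T_0)$ so small that $2V(T_0)\le\lambda_j$ for $j>J$. Let $w(t,\lambda)$ solve $w_{tt}=(V-\lambda)w$ with $w=1$ and $w_t=0$ at $t=0$. Iterating the formula
\[
w(t,\omega^2)=\cos t\omega+\int_0^t\frac{\sin(t-t')\omega}{\omega}V(t')w(t',\omega^2)\,dt'
\]
shows that $w(t,\omega^2)$ has type $t$, with a positive measure. Therefore, for $\lambda\ge0$ and $0\le t\le T_0$,
\begin{equation}\label{w1}
|w(t,\lambda)|\le w(t,0),\qquad |\partial_\lambda w(t,\lambda)|\le T_0^2w(t,0),\qquad \cosh\kappa t\le w(t,0)\le e^{\mu/4}.
\end{equation}
Since $w_t^2+(\lambda-V)w^2$ is nonincreasing in $t$, we also have
\begin{equation}\label{w2}
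w^2\le2,\qquad w_t^2\le\lambda\qquad\text{if }\lambda\ge2V(T_0).
\end{equation}

\begin{proposition}\label{uc}
Let $z\in M$ and $0<T\le D$, and put $\Omega(T)=\{(t,x):t\ge0,\ t+d(x,z)<T\}$. Let $v$ be a finite real combination of eigenfunctions, and let $W(t)=w(t,P)v$. Then
\[
\int_{\Omega(T-4/\mu)}W^2\le\mu^C\Big(\|v\|_{H^1}^2+\int_{\Omega(T)\cap\{x\in B(z,r_1)\}}\big(W_t^2+|\nabla W|^2+W^2\big)\Big).
\]
\end{proposition}

\begin{proof}
The function $W$ solves $W_{tt}=\Delta W+(V-q)W$. Write $\mathcal D$ for the bracket on the right of the claimed inequality, and set
\[
e=W_t^2+|\nabla W|^2,\qquad \Lambda=W_t^2-|\nabla W|^2+VW^2 .
\]
For a function $a$ and a vector field $Z$, integration by parts gives
\begin{multline}\label{ident}
\frac d{dt}\int_M a(e-VW^2)+2W_t\,ZW=\int_M a_t(e-VW^2)+2W_t\langle Z_t-\nabla a,\nabla W\rangle\\
-2\langle\nabla_{\nabla W}Z,\nabla W\rangle-\Lambda\operatorname{div}Z-aV'W^2-2qW(aW_t+ZW).
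\end{multline}

\emph{Step 1: the weights.} Let $G(u)=\int_0^\infty(u+\tau)_+^3\,\mu^3e^{-\mu^3\tau}d\tau$ and $H=G'+\beta G$. The functions $G,G',G''$ are positive and increasing, and
\[
G\ge u_+^3,\qquad G''\le\mu^3G'\le\mu^6G,\qquad G'^2\le2GG'',\qquad H\le e^{\mu^3u}\quad(u\le0).
\]
Let $\tilde d$ be the distance of $\tilde g$, and let $b=c/\beta$ with $c$ small. For $y\in M$ define
\[
u=u_y(t,x)=T-2/\mu-t-\tilde d(x,y)-\tilde d(y,z).
\]
Let $\chi=\chi_0(\tilde d(x,y)/b)$. Here $\chi_0$ increases from $0$ to $1$ on $[\frac12,1]$, equals $1$ on $[1,5]$, decreases to $0$ on $[5,6]$, vanishes elsewhere, and satisfies $\chi_0'^2\le C\chi_0$. On the support of $\chi$ the function $u$ is smooth. Put
\[
\xi=\nabla u,\quad W_\xi=\langle\xi,\nabla W\rangle,\quad X=W_t+W_\xi,\quad \Theta=|\nabla W|^2-W_\xi^2 .
\]
Lemma \ref{smooth} and Hessian comparison give $0\le1-|\xi|^2\le C\mu^{-10}$, whence $\Theta\ge0$. They also give
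\[
|\Delta u|\le C\beta,\qquad |\nabla^2u(\nabla W,\nabla W)|\le C\beta(\Theta+\mu^{-10}e),
\]
because the $\tilde g$-Hessian of $u$ vanishes in the radial direction. Write $\nabla\chi=\dot\chi\xi$. Then $|\dot\chi|\le C\beta$ and $\dot\chi^2\le C\beta^2\chi$, and $\dot\chi>0$ only where $5b\le\tilde d(x,y)\le6b$.

\emph{Step 2: a fixed $y$.} Take $a=\chi H(u)$ and $Z=\chi G'(u)\xi$ in \eqref{ident}. The quantity being differentiated is $\mathcal A_y-\mathcal N_y$, where
\[
\mathcal A_y=\int_M\chi\big(G'(X^2+\Theta)+\beta Ge\big),\qquad \mathcal N_y=\int_M\chi HVW^2 .
\]
The integrand on the right of \eqref{ident} equals
\begin{align*}
&-2\chi G''X^2-\dot\chi G'(X^2-\Theta+VW^2)-\chi G'\big(2\nabla^2u(\nabla W,\nabla W)+\Lambda\Delta u\big)\\
&-\beta\chi G'(X^2+\Theta-VW^2)-2\beta\dot\chi GW_tW_\xi+(1-|\xi|^2)(\chi G''+\dot\chi G')\Lambda\\
&-\chi HV'W^2-2q\chi W(G'X+\beta GW_t).
\end{align*}
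Note that $\Lambda=X(W_t-W_\xi)-\Theta+VW^2$ and $X^2\le C|X|\sqrt e$. Since $G'^2\le2GG''$,
\[
C(\beta\chi+|\dot\chi|)G'|X|\sqrt e\le\chi G''X^2+C\beta^2Ge .
\]
The terms carrying $\mu^{-10}$ are at most $G(e+VW^2)$. As $V'=A_0\beta V$, we obtain
\begin{equation}\label{fixedy}
\begin{split}
(\mathcal A_y-\mathcal N_y)'\le{}& C\beta\mathcal A_y-A_0\beta\mathcal N_y+C\beta\int_{5b\le\tilde d(x,y)\le6b}G'\Theta\\
&+C\beta\int_{\tilde d(x,y)\le6b}(\beta Ge+HVW^2).
\end{split}
\end{equation}

\emph{Step 3: averaging in $y$.} Let $\mathcal A$ and $\mathcal N$ be the integrals of $\mathcal A_y$ and $\mathcal N_y$ against the $\tilde g$-volume in $y$. Fix $(t,x)$. We move the points $y$ at which $\chi<1$ into the region where $\chi=1$, without decreasing $u_y$. All geodesics here are those of $\tilde g$.

If $5b\le\tilde d(x,y)\le6b$, move $y$ by $2b$ towards $x$. This leaves $\xi$ and $\Theta$ unchanged, and the Jacobian is bounded below.

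If $\tilde d(x,y)\le b$ and $\tilde d(x,z)\ge r_1/2$, move $y$ by $3b$ towards $z$ along a minimizing geodesic. The new point is at distance between $2b$ and $4b$ from $x$. Off the cut locus of $z$ this map is injective, and its Jacobian is bounded below by Bishop's comparison theorem, since $b\beta\le1$. The direction $\xi$ may change, but the last integral in \eqref{fixedy} does not involve $\xi$.

The triangle inequality shows that $u_y$ does not decrease in either case. Since $G$, $G'$ and $H$ are increasing, \eqref{fixedy} yields
\begin{equation}\label{gron}
(\mathcal A-\mathcal N)'\le C_1\beta(\mathcal A+\mathcal N)-A_0\beta\mathcal N+\mathcal R,
\end{equation}
where $C_1$ is independent of $A_0$ and $\mathcal R(t)\ge0$ collects the errors from $x\in B(z,r_1)$.

Outside $\Omega(T)$ we have $u_y\le-1/\mu$, so $H\le e^{-\mu^2}$. By \eqref{w1} and \eqref{w2}, $\int_M(e+VW^2)\le e^{\mu}\|v\|_{H^1}^2$ at all times. Hence
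\[
\mathcal A(0)+\mathcal N(T_0)+\int_0^{T_0}\mathcal R\le\mu^C\mathcal D .
\]

\emph{Step 4.} Choose $A_0=3C_1$. Then \eqref{gron} reads
\[
(\mathcal A-\mathcal N)'\le C_1\beta(\mathcal A-\mathcal N)-C_1\beta\mathcal N+\mathcal R .
\]
Multiply by $e^{-C_1\beta t}$ and integrate. As $\mathcal A,\mathcal N\ge0$, we get $\int_0^{T_0}\mathcal N\le\mu^C\mathcal D$.

Let $(t,x)\in\Omega(T-4/\mu)$ with $x\notin B(z,r_1)$. Consider the point at distance $3b$ from $x$ on a minimizing geodesic to $z$. For all $y$ within $1/(2\mu)$ of it, $\chi=1$ and $u_y\ge1/\mu$. Thus $\int\chi H\,dy\ge c\mu^{-n-3}$, and the proposition follows.
\end{proof}

\section{Localization of the transformation kernel}\label{sec-kernel}

Assume the hypotheses of Theorem \ref{T1}. For small $\e>0$ put
\[
h=\mu^{-1+\e},\qquad N=\lceil\mu^\e\rceil,\qquad r=\mu^{-1+3\e}.
\]
A quantity is \emph{negligible} if it is at most $C\exp(-c\mu^{\e/2})$. Define
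\[
\sm(\omega)=\frac{\int_0^hw(t,\omega^2)\,dt}{\int_0^hw(t,0)\,dt},\qquad \sn=1-(1-\sm^2)^N .
\]
The function $\sm$ is the cosine transform of a probability measure on $[0,h]$. Hence $0\le\sn\le1$, and $1-\sn$ is negligible for $0\le\omega\le1/(2h)$. Moreover $\sn=\sm\,\mathsf p$, where $|\mathsf p|\le N$ and $\mathsf p$ has type $(2N-1)h$. The \emph{transformation kernel} is
\[
\K(x,y)=\sum_{j\le J}\sn\Big(\sqrt{\lambda_j^1}\Big)\phi_j^1(x)\phi_j^2(y),\qquad (x,y)\in M_1\times M_2.
\]
By \eqref{spec}, $|\K|\le C\mu^n$ and $\K$ is $\mu^C$-Lipschitz. Exchanging the roles of the two manifolds changes $\K$ negligibly. We write $x\sim y$ if
\[
|d_1(x,z)-d_2(y,z)|\le8\mu^{-1+2\e}\qquad\text{for all }z\in B(p,r_1).
\]

\begin{proposition}\label{local}
The kernel $\K(x,y)$ is negligible unless $x\sim y$. Every point of either manifold is related to some point of the other.
\end{proposition}

\begin{proof}
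Let $z\in B(p,r_1)$, and let $f\in H^1(M_1)$ have norm $1$ and vanish on $B_1(z,T)$. Put $v=\sum_{j\le J}\langle f,\phi_j^1\rangle\phi_j^2$ and $W=w(t,P_2)v$.

The function $w(t,P_1)f$ vanishes for $t+d_1(x,z)<T$. We compare it with $W$ on $B(z,r_1)$. By \eqref{w2}, its terms with $j>J$ have bounded total energy. For $j\le J$, Caccioppoli's inequality gives $\|\phi^1_j-\phi^2_j\|_{H^1(B(z,r_1))}\le\mu^Ce^{-\mu/2}$. By \eqref{w1} and the equation for $w$, the difference of the terms with $j\le J$ therefore also has bounded energy.

Proposition \ref{uc} on $M_2$ now gives $\|W\|_{L^2(\Omega(T-4/\mu))}\le\mu^C$. Integrate over $0<t<h$ and divide by $\int_0^hw(t,0)\,dt\ge\kappa^{-1}\sinh\kappa h$. Since $\kappa h=\mu^{\e-o(1)}$, the function $\sm(\sqrt{P_2})v$ is negligible in $L^2(B_2(z,T-2h))$.

Apply this to $f=\mathsf p(\sqrt{P_1})f_0$, where $f_0$ is supported in $B_1(x,h)$, with $T=d_1(x,z)-2Nh$. We find that $\int\K(x',\cdot)f_0(x')\,dx'$ has $L^2$ norm on $B_2(z,T-2h)$ at most a negligible multiple of $\|f_0\|_{H^1}$. Take for $f_0$ a bump of integral $1$ whose radius is a small power of this negligible factor. Since $\K$ is $\mu^C$-Lipschitz, $\K(x,y)$ is negligible when $d_2(y,z)<d_1(x,z)-4Nh$. The opposite case is symmetric.

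The last assertion follows from \eqref{spec} and the identity
\begin{equation}\label{ground}
\int\K(x,y)\phi^2_1(y)\,dV_2(y)=\sn\Big(\sqrt{\lambda^1_1}\Big)\phi_1^1(x),
\end{equation}
together with its counterpart in the other variable.
\end{proof}

The next lemma is a version of the bi-Lipschitz property of distance coordinates in \cite{Iv} and \cite[Section 3]{Lu}. We need to know how the constant depends on the curvature.

\begin{lemma}\label{distance}
Let $M\in\M_s$ and $\mu^{-1}\le\eta\le\mu^{-1/2}$. If $|d(x,z)-d(x',z)|\le\eta$ for all $z\in B(p,r_1)$, then $d(x,x')\le e^{C\beta}\eta$.
\end{lemma}

\begin{proof}
After doubling $\eta$, we may work with $\tilde g$. Let $\theta$ be the direction of a minimizing geodesic from $y$ to $z$, with $d(y,z)\ge c$. For unit $v$ and small $t$, Hessian comparison gives
\begin{equation}\label{semi}
d(\exp_ytv,z)\le d(y,z)-t\langle v,\theta\rangle+C\beta t^2 .
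\end{equation}

Choose a ball $B'$ of radius $r_1/10$ whose triple lies in $B(p,r_1)$ and misses $x$. Let $v$ be the direction of a minimizing geodesic from $x$ to $x'$. By volume comparison, the directions of the minimizing geodesics from $x$ to $B'$ have measure at least $e^{-C\beta}$. So one of them, $\theta$, leading to some $z'\in B'$, has $|\langle v,\theta\rangle|\ge e^{-C\beta}$. Let $z$ be the point of this geodesic at distance $r_1/10$ from $z'$. Then
\[
d(x',z')\ge d(x',z)+d(z,z')-2\eta .
\]

Let $\vartheta$ be the angle at $z$ between the geodesic to $x$ and a minimizing geodesic to $x'$. Apply \eqref{semi} at $z$, along the latter geodesic and with target $z'$. This gives $t(1-\cos\vartheta)\le2\eta+C\beta t^2$, and $t=\sqrt\eta$ yields $\vartheta\le C\beta\eta^{1/4}$.

By the Jacobi equation, the geodesic flow up to time $D$ is $e^{C\beta}$-Lipschitz on the unit tangent bundle. Hence $d:=d(x,x')\le e^{C\beta}\eta^{1/4}$. Moreover, the direction from $x'$ to $z$ is within $e^{C\beta}\eta^{1/4}$ of the parallel transport of $\theta$ to $x'$. Using \eqref{semi} at both $x$ and $x'$, we get
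\[
d\,|\langle v,\theta\rangle|\le\eta+e^{C\beta}\eta^{1/4}d .
\]
The last term can be absorbed, since $\eta\le2\mu^{-1/2}$.
\end{proof}

In particular, the points related to a given point form a set of diameter at most $r$. Thus
\begin{equation}\label{mass}
\int|\K(x,y)|\,dV_2(y)\le C\mu^nr^n=C\mu^{3n\e},
\end{equation}
and likewise in the other variable.

\begin{lemma}\label{rough}
If $x\sim y$ and $x'\sim y'$, then $|d_1(x,x')-d_2(y,y')|\le\mu^{-\e/4}d_1(x,x')+Cr$.
\end{lemma}

\begin{proof}
Put $d=d_1(x,x')$ and $t=(d+r)^2\mu^{-\e/3}$. Let $f,f'$ be the indicators of $B_1(x,h)$ and $B_1(x',h)$, and let $F,F'$ be their images under $\K$. By Proposition \ref{local} and Lemma \ref{distance}, $F$ and $F'$ are negligible outside $B_2(y,r)$ and $B_2(y',r)$ respectively. Since $t\ge h^2\mu^\e$, the difference
\[
\langle e^{-tP_1}f,f'\rangle-\langle e^{-tP_2}F,F'\rangle
\]
is negligible.

The Ricci bound and \cite{CY,Dav} give the lower bound $ct^{-n/2}e^{-d_1^2/4t}$ for the kernel of $e^{-tP_1}$. So the first product is at least $\mu^{-C}e^{-(d+2h)^2/4t}$, which exceeds any negligible quantity. By the Davies--Gaffney inequality, the second is at most $C\exp(-(d_2(y,y')-2r)_+^2/4t)$ plus a negligible term. Therefore
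\[
(d_2(y,y')-2r)_+^2\le(d+2h)^2+Ct\log\mu .
\]
This inequality and its symmetric version prove the lemma.
\end{proof}

\section{Determination of the metric and the potential}\label{sec-moments}

We keep $\e$ and $\K$ as above, and put
\[
L=\mu^{3n\e},\qquad \rho=L^{64}/\mu,\qquad j_*=\min\{s,l+2\}.
\]
In this section $O(\rho^j)$ means a bound $CL^a\rho^j$, where $a$ depends only on $s$. A subscript indicates the norm. For a distribution, the bound is multiplied by the $C^{M_0}$ norm of the test function, where $M_0$ may depend on $\e$. We take $\e$ small in terms of $n$ and $s$. All polynomials have degree bounded in terms of $s$, unless their degree is named. We work in a ball of $\R^n$ of large fixed radius. A bounded number of steps will shrink this ball, and we start with one so large that the final radius exceeds $10$.

We shall use three elementary facts.
\begin{itemize}
\item A distribution whose derivatives of order $d$ are $O(\rho^j)$ is a polynomial of degree less than $d$, up to $O(\rho^j)$.
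\item The second derivatives of a vector field $\Xi$ are linear combinations of the first derivatives of its symmetrized gradient $\sym\nabla\Xi$.
\item All norms on polynomials of bounded degree are equivalent.
\end{itemize}

\subsection{Charts and moments}
Compose a harmonic chart with a quadratic map so that the metric is Euclidean to first order at the origin, and dilate by $\rho$. We call the result a \emph{standard chart}. An \emph{admissible chart} is a standard chart composed with a polynomial map that is within $O(\rho^2)$ of a rigid motion. In such a chart, $g_i$ denotes the pulled-back metric divided by $\rho^2$, and $\cP_i=\rho^2P_i$.

Choose $\alpha$ in Section \ref{sec-pre} with $\rho^{\alpha-1}\le L$. Taylor's formula gives
\begin{equation}\label{chart}
g_i=\text{polynomial}+O_{C^1}(\rho^s)=I+O_{C^1}(\rho^2),\qquad \rho^2q_i=\text{polynomial}+O_{C^0}(\rho^{l+2}).
\end{equation}
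Together with the transformation law of the Christoffel symbols, it also shows that every transition map $\tau$ satisfies
\begin{equation}\label{trans}
\tau=\text{polynomial}+O_{C^2}(\rho^s)=\text{rigid motion}+O_{C^2}(\rho^2).
\end{equation}
Thus $\cP_i=-\Delta+\mathcal B_i$, where $\Delta$ is now the Euclidean Laplacian. The coefficients of $\mathcal B_i$ are polynomials of size $O(\rho^2)$, up to $O_{C^0}(\rho^{j_*})$.

Let $\varphi$ be a standard chart of $M_1$ and $\psi$ an admissible chart of $M_2$. The pair $(\varphi,\psi)$ is \emph{aligned} if $\sim$ relates $\varphi(x)$ only to points $\psi(y)$ with $|x-y|\le L^{-2}$, and conversely. Its \emph{centre} is $\varphi(0)$. For an aligned pair, put $X=(x+y)/2$ and $Y=x-y$, and define
\[
k(A)=\rho^{-n}\iint\K(\varphi(x),\psi(y))A(x,y)\,dV_1dV_2,\qquad \iota(A)=\rho^{-n}\int A(x,x)\,dV_1,
\]
and $k'=k-\iota$. The measure $k$ is negligible for $|Y|>L^{-2}$, so we omit cutoffs in $Y$. By \eqref{mass} it has mass at most $CL$. Its \emph{first moment} is the vector-valued distribution $\fm(a)=k(a(X)\cdot Y)$.

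Since the eigenvalues are close, $k((\cP_{1,x}-\cP_{2,y})A)$ is negligible. Also $\iota((\cP_{1,x}-\cP_{1,y})A)=0$ and $\Delta_x-\Delta_y=2\nabla_X\cdot\nabla_Y$. Hence, up to a negligible error,
\begin{equation}\label{ultra}
-2k'(\nabla_X\cdot\nabla_YA)+k'\big((\mathcal B_{1,x}-\mathcal B_{2,y})A\big)=\iota\big((\cP_{2,y}-\cP_{1,y})A\big).
\end{equation}

By \eqref{ground}, $\int\K\,dV_2=c_0+O(\rho)$ in the chart, where $c_0$ is a constant with $c\le c_0\le C$. Suppose that the coordinate $y$ is replaced by $y+\Xi(y)$, with $\|\Xi\|_{C^1}\le CL^{-2}$. The new first moment is
\[
\fm^{\rm new}(a)=k\big(a(X+\tfrac12\Xi(y))\cdot(Y-\Xi(y))\big).
\]
Using $|Y|\le L^{-2}$ and the mass bound, we get, again up to a negligible error,
\begin{equation}\label{shift}
\Big|\fm^{\rm new}(a)-\fm(a)+c_0\int a\cdot\Xi\Big|\le CL^{-1}\|\Xi\|_{C^1}\|a\|_{C^1}.
\end{equation}

\begin{definition}
For $2\le j\le s$, an aligned pair has \emph{order $j$} if
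\[
g_1-g_2=O_{C^1}(\rho^j),\qquad \fm=O(\rho^j),\qquad k'=O(\rho^{j-2}).
\]
\end{definition}

\begin{lemma}\label{start}
Every point of $M_1$ is the centre of a pair of order $2$.
\end{lemma}

\begin{proof}
Take standard charts centred at related points. The relation $\sim$ grows with $\e$, so we may apply Lemma \ref{rough} with $48n\e$ in place of $\e$. It shows that $\sim$ distorts Euclidean distances in the charts by at most $CL^{-4}$. Comparing inner products with a fixed frame, we see that $\sim$ is within $CL^{-4}$ of a rigid motion. After composing $\psi$ with this motion, $|Y|\le CL^{-4}$ on related points.

For any aligned pair, \eqref{ultra} with $A=S_{ab}(X)Y_aY_b$ gives $\sym\nabla\fm=O(\rho^2)$. So $\fm=c_0\Xi+O(\rho^2)$ for a Euclidean Killing field $\Xi$. For our pair, $\|\Xi\|\le CL^{-3}$. Replace the coordinate $y$ by its image under the time-one flow of $\Xi$. By \eqref{shift}, the new Killing field has size at most $CL^{-1}\|\Xi\|+O(\rho^2)$.

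Repeat this a number of times depending only on $\e$ and $n$. The total displacement is at most $CL^{-3}$, so the pairs stay aligned, and we end with $\fm=O(\rho^2)$. The other two conditions are automatic for $j=2$.
\end{proof}

\begin{lemma}\label{compat}
Let $(\varphi,\psi)$ and $(\varphi',\psi')$ have order $j$, with centres at distance at most $5\rho$. Then $\tau_1=\varphi'^{-1}\circ\varphi$ and $\tau_2=\psi'^{-1}\circ\psi$ satisfy $\tau_1-\tau_2=O_{C^2}(\rho^j)$.
\end{lemma}

\begin{proof}
Write $\tau_1\circ\tau_2^{-1}=\mathrm{id}+\Xi$. Alignment and \eqref{trans} give $\|\Xi\|_{C^2}\le CL^{-2}$. This map preserves $g_1$, written in the chart $\varphi'$, up to $O_{C^1}(\rho^j)$. By \eqref{chart},
\[
\|\sym\nabla\Xi\|_{C^1}\le O(\rho^j)+CL^{-1}\|\Xi\|_{C^2}.
\]
So $\Xi$ is within a constant times this quantity of a Killing field in $C^2$.

Consider the first moment in the coordinates $(\tau_1(x),\tau_1(y))$. By \eqref{trans}, its test function is a sum of three terms in the coordinates $(x,y)$. The first has the form $\tilde a(X)\cdot Y$. The second is smooth, has size $O(\rho^2)$ and vanishes on the diagonal. The third is $O_{C^0}(\rho^s)$. Since $\fm=O(\rho^j)$ and $k'=O(\rho^{j-2})$, this moment is $O(\rho^j)$.

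The moment in the coordinates $(\tau_1(x),\tau_2(y))$ is $O(\rho^j)$ by hypothesis. So \eqref{shift} bounds $\Xi$, as a distribution, by $O(\rho^j)+CL^{-1}\|\Xi\|_{C^1}$. This controls its Killing part, and absorption gives $\|\Xi\|_{C^2}=O(\rho^j)$.
\end{proof}

\subsection{Transport from the observation set}
For $2\le j\le j_*$, consider the following statement.
\begin{equation*}
\text{Each point of $M_1$ is the centre of a pair of order $j$ with }\rho^2(q_1-q_2)=O_{C^0}(\rho^j).\tag{$H_j$}
\end{equation*}
Lemma \ref{start} proves $(H_2)$.

\begin{lemma}\label{transport}
If $(H_j)$ holds, then its pairs satisfy $k'=O(\rho^{j-1})$.
\end{lemma}

\begin{proof}
First let the centre lie in $B(p,r_1)$, and consider the aligned pair $(\varphi,\varphi)$. Here we may replace $\phi_i^2$ by $\phi_i^1$ in $\K$, with negligible error. Let $E$ be the spectral projection of $P_1$ onto $[1/(4h^2),\infty)$. Let $\cP^0$ be an operator with polynomial coefficients such that $\cP_1-\cP^0$ has coefficients $O_{C^0}(\rho^{j_*})$. For a test function $u$, in the rescaled $L^2$ norm,
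\[
\|Eu\|\le(2h/\rho)^2\|E\cP_1u\|\le(2h/\rho)^2\|E\cP^0u\|+O(\rho^{j_*}).
\]
The ratio $h/\rho$ is a negative power of $\mu$, so iteration gives $\|Eu\|=O(\rho^{j_*})$. Below $1/(4h^2)$ the multiplier $\sn$ equals $1$ up to a negligible error. Expanding test functions $A$ into products by Fourier series, we obtain $k'=O(\rho^{j_*})$ for this pair. In particular it has order $j$. By Lemma \ref{compat}, every pair of order $j$ centred in $B(p,r_1)$ has $k'=O(\rho^j)$.

For the pairs in $(H_j)$, equation \eqref{ultra} and the structure of $\mathcal B_i$ give
\begin{equation}\label{flat}
k'(\nabla_X\cdot\nabla_YA)=O(\rho^j).
\end{equation}
Let $\theta$ be a unit vector, let $0\le\sigma\le1$, and let $d\ge0$ be an integer. Write $a(X-\sigma\theta)-a(X)=\theta\cdot\nabla\tilde a(X)$, and take $A=\tilde a(X)(\theta\cdot Y)^{d+1}$ in \eqref{flat}. We get
\begin{equation}\label{step}
k'\big(a(X-\sigma\theta)(\theta\cdot Y)^d\big)=k'\big(a(X)(\theta\cdot Y)^d\big)+O(\rho^j).
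\end{equation}

Now let $\theta$ be the direction of a minimizing geodesic from a given centre to $B(p,r_1)$. Divide the geodesic into at most $C/\rho$ pieces of length $\sigma\rho$. At the division points take pairs as in $(H_j)$. Rotate both charts of each pair so that the frames $d\varphi(0)$ are parallel along the geodesic.

By \eqref{chart}, consecutive charts of $M_1$ differ by the translation $x\mapsto x-\sigma\theta$, up to $O(\rho^2)$. By Lemma \ref{compat}, the transition map on $M_2$ agrees with the one on $M_1$ up to $O(\rho^j)$. Use \eqref{trans}, the bound $k'=O(\rho^{j-2})$ and \eqref{step}. They show that $k'(a(X)(\theta\cdot Y)^d)$ changes by $O(\rho^j)$ from one pair to the next. It is $O(\rho^j)$ for the last pair, and hence $O(\rho^{j-1})$ for the first.

This quantity is a homogeneous polynomial of degree $d$ in $\theta$. By Bishop's theorem, the directions $\theta$ considered have measure at least $c$. Hence all its coefficients are $O(\rho^{j-1})$. Finally, expand a general test function in powers of $Y$. The remainder of order $d$ contributes at most $CL^{1-2d}$, which is below $\rho^s$ for $d$ large in terms of $\e$.
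\end{proof}

The next lemma deals with the rough parts of the coefficients.

\begin{lemma}\label{upgrade}
If $k'=O(\rho)$, then $k'(f(x)A)$ and $k'(f(y)A)$ are $O(\rho)\|f\|_{L^\infty}$ for all bounded $f$ and all test functions $A$.
\end{lemma}

\begin{proof}
Let $\mathcal S:L^2(M_2)\to L^2(M_1)$ have kernel $\K$. It is a contraction, and $\cP_1\mathcal S-\mathcal S\cP_2$ is negligible. For a test function $v$ put $Rv=\zeta\mathcal Sv-v$, where the cutoff $\zeta$ equals $1$ on a fixed neighbourhood of the support of $v$. By elliptic regularity, $\mathcal Sv$ is bounded in $H^2$ and is negligible in $H^1$ on the support of $\nabla\zeta$. Thus $\Delta Rv=R\Delta v+O_{L^2}(\rho^2)$.

By hypothesis, $Rv=O_{H^{-2d}}(\rho)$ for some $d$. Consequently
\[
(1-\Delta)^dRv=R(1-\Delta)^dv+O_{H^{-2d}}(\rho^2)=O_{H^{-2d}}(\rho),
\]
that is, $Rv=O_{L^2}(\rho)$. Expanding $A$ into products proves the first claim. The second follows in the same way from $\mathcal S^*$.
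\end{proof}

\subsection{Gaining one order}

\begin{proposition}\label{gain}
If $(H_j)$ holds, then its pairs satisfy
\[
\rho^2(q_1-q_2)=O_{C^0}(\rho^{j+1}+\rho^{l+2}).
\]
If moreover $j<s$, then $\psi$ can be changed by $O(\rho^j)$ so that the pair has order $j+1$ and this estimate persists.
\end{proposition}

\begin{proof}
By Lemmas \ref{transport} and \ref{upgrade}, the term with $\mathcal B_i$ in \eqref{ultra} is $O(\rho^{j+1})$. With $\mathsf h=g_2-g_1$,
\[
\cP_2-\cP_1=\mathsf h_{ab}\partial_a\partial_b+\big(\partial_a\mathsf h_{ab}-\tfrac12\partial_b\mathsf h_{aa}\big)\partial_b+\rho^2(q_2-q_1)+O(\rho^{j+2}).
\]
Take $A=f(X)+S_{ab}(X)Y_aY_b$ with $S$ symmetric. On the diagonal, $\partial_{y_b}A=\frac12\partial_bf$ and $\partial_{y_a}\partial_{y_b}A=\frac14\partial_a\partial_bf+2S_{ab}$. After an integration by parts, \eqref{ultra} becomes
\begin{equation}\label{linear}
-4\fm(\operatorname{div}S)=\int\mathsf h_{ab}\Big(2S_{ab}-\tfrac14(\partial_a\partial_bf-\delta_{ab}\Delta f)\Big)+\rho^2\int(q_2-q_1)f+O(\rho^{j+1}).
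\end{equation}

The tensor $S_{ab}=\frac18(\partial_a\partial_bf-\delta_{ab}\Delta f)$ is divergence free and cancels the term with $\mathsf h$. So $\rho^2(q_2-q_1)=O(\rho^{j+1})$ as a distribution. It is a polynomial up to $O_{C^0}(\rho^{l+2})$, and the first claim follows.

Next take $f=0$. Then \eqref{linear} says that $2\sym\nabla\fm=\mathsf h+O(\rho^{j+1})$. Since $j<s$, the tensor $\mathsf h$ is a polynomial up to $O_{C^1}(\rho^{j+1})$. Hence there is a polynomial field $\Xi=O(\rho^j)$ with
\[
\fm=\Xi+O(\rho^{j+1}),\qquad 2\sym\nabla\Xi=\mathsf h+O_{C^1}(\rho^{j+1}).
\]
Replace $\psi$ by $\psi\circ(\mathrm{id}-\Xi)$. This changes $g_2$ by $-2\sym\nabla\Xi+O_{C^1}(\rho^{j+1})$. Since $k'=O(\rho)$, it changes $\fm$ by $-\Xi+O(\rho^{j+1})$. It changes $k'$ by $O(\rho^j)$ and $q_2\circ\psi$ by $O(\rho^{j+1})$. The pair stays aligned, because the displacements made in Lemma \ref{start} and here total at most $CL^{-3}$. So it has order $j+1$.
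\end{proof}

\section{Instability}\label{sec-inst}

\subsection{From resolvents to eigenfunctions}
Close operators need not have close eigenfunctions, because of small spectral gaps. We remove this obstacle with a small random potential, in the manner of Wegner and Minami estimates.

Fix a closed manifold with a volume form, and open sets $N_0\Subset N_1\Subset N_2$, where $N_0$ is a coordinate ball. In the next lemma, all Schr\"odinger operators have this volume form and have uniformly elliptic coefficients bounded in $C^1$.

\begin{lemma}\label{transfer}
Let $P_\pm$ be unitarily equivalent Schr\"odinger operators that agree on $N_2$, with resolvents $R_\pm(z)$. Suppose that
\begin{equation}\label{res}
\|1_{N_2}(R_+(z)-R_-(z))1_{N_2}\|\le\eta Z^2|\Im z|^{-2}\qquad(\Re z\le Z,\ 0<|\Im z|\le1).
\end{equation}
Let $B$ be a differential operator supported in $N_1$ such that $P_\pm+B$ are again Schr\"odinger operators. There is $c>0$ with the following property. If $\eta$ is small and $1/c\le Z\le\eta^{-c}$, then there is a smooth $a$ supported in $N_1$, with $\|a\|_{C^l}\le\eta^c$, such that the eigenpairs of $P_\pm+B+a$ with eigenvalue below $Z/2$ are $\eta^c$-close in $\R\times C^{0,1}(N_0)$, for a suitable choice of eigenbases.
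\end{lemma}

\begin{proof}
Let $a$ be any bounded smooth potential supported in $N_1$. Put $B'=B+a$ and $P^t_\pm=P_\pm+tB'$ for $0\le t\le1$. Their resolvents satisfy
\[
R^t_+-R^t_-=(1-tR^t_+B')(R_+-R_-)(1-tB'R^t_-).
\]
So \eqref{res} persists, for $-C\le\Re z\le Z$, with higher powers of $Z/|\Im z|$. Let $\tau=\eta^{c_2}$ with $c_2$ small. Let $f$ be supported in $[-C,Z]$ and satisfy $|f^{(d)}|\le C_d\tau^{-d}$. The Helffer--Sj\"ostrand formula gives
\begin{equation}\label{HS}
\|1_{N_2}(f(P^t_+)-f(P^t_-))1_{N_2}\|\le\eta^{1/2}.
\end{equation}

We have $\frac d{dt}\operatorname{Tr}f(P_\pm^t)=\operatorname{Tr}B'f'(P^t_\pm)$. Apply the same estimate to $f'(\lambda)$ and $\lambda f'(\lambda)$, and use interior elliptic regularity and the rank bound $CZ^{n/2}$. Since $P^0_\pm$ are isospectral, we obtain $|\operatorname{Tr}f(P^1_+)-\operatorname{Tr}f(P^1_-)|<1$. Taking smoothed step functions for $f$ shows that the eigenvalues $\lambda_j^\pm$ of $P_\pm^1$ below $3Z/4$ satisfy $|\lambda_j^+-\lambda_j^-|\le\tau$.

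Fix $N_0\Subset N'\Subset N_1$, and let $\tau_1=\tau^{c_3}$ with $c_3$ small. The constant $c$ is chosen last, so every fixed power of $Z$ is small compared with $\tau_1^{-1}$. Call a normalized eigenfunction of $P^1_+$ \emph{visible} if its $L^2(N')$ norm is at least $\tau_1$. We claim that $a$ can be chosen so that every visible eigenfunction with eigenvalue below $Z$ has its eigenvalue at distance at least $10\tau$ from the others, counted with multiplicity.

Take bumps $a_\nu\ge0$ of width $\varpi=\tau_1^3$ and height $\varpi^{l+1}$, centred on a $\varpi$-net of $N'$ and with bounded overlap. Let $a=\sum t_\nu a_\nu$, with $t_\nu\in[0,1]$ independent and uniform. Suppose that one of $\phi_j,\phi_{j+1}$ is visible. These functions are $Z^C$-Lipschitz. So for some $\nu$, the $2\times2$ matrix of $a_\nu$ on their span is close to a rank-one matrix, and its traceless part has norm at least $\tau_2=c\varpi^{n+l+1}\tau_1^2$.

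Vary $t_\nu$ alone, and put $\gamma=\lambda_{j+1}-\lambda_j$. The sums $\Sigma_j=\lambda_1+\dots+\lambda_j$ are concave and $j$-Lipschitz. Hence $\gamma'$, where $\gamma=\Sigma_{j+1}-2\Sigma_j+\Sigma_{j-1}$, has total variation at most $Cj$. Outside a finite set of $t_\nu$, analytic perturbation theory gives the following. If $\gamma=0$, the matrix is scalar. If $\gamma>0$, the difference of its diagonal entries is $\gamma'$, and its off-diagonal entry $o$ satisfies $2o^2/\gamma\le-\Sigma_j''$. Also, integration by parts gives
\[
\int_{\{\gamma<10\tau\}}\gamma'^2=\int\big(\min\{\gamma,10\tau\}\big)'\gamma'\le Cj\tau .
\]
Thus the set of $t_\nu$ for which $\gamma<10\tau$ and the traceless part is at least $\tau_2$ has measure at most $Cj\tau/\tau_2^2$. For $c_3$ small, the sum of these bounds over $\nu$ and $j\le CZ^{n/2}$ is less than $1$. This proves the claim.

Finally, apply \eqref{HS} with $0\le f\le1$ equal to $1$ within $\tau$ of $\lambda_j^+$ and supported within $2\tau$ of it. If $\phi_j^+$ is visible, then $f(P^1_\pm)$ is the projection onto $\phi_j^\pm$. So these eigenfunctions are $C\eta^{1/4}$-close in $L^2(N')$ after a change of sign. Otherwise no eigenfunction contributing to $f(P_+^1)$ is visible, and
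\[
\|\phi^-_j\|^2_{L^2(N')}\le CZ^{n/2}\tau_1^2+\eta^{1/2}.
\]
In both cases, interpolation with the $C^{1,1/2}$ bound $Z^C$ completes the proof.
\end{proof}

\subsection{A perturbation hidden at all frequencies}
Let $M=\R/20\Z\times\R/2\pi\Z\times(\R/100\Z)^{n-2}$, with coordinates $(r,\theta,x')$ and metric
\[
dr^2+f(r)^2d\theta^2+|dx'|^2 .
\]
Here $f=1$ for $|r|\le3$, and $f=\gamma$ for $5\le r\le15$, where $\gamma$ is a small absolute constant. Put $N_2=\{6<r<14\}$ and $N_1=\{7<r<13\}$.

For $0<\e\le1$ let $\chi_\e(r)=\exp(1-(1-r^2)^{-1/\e})$ on $(-1,1)$, extended by zero. Then $|\chi_\e^{(d)}|\le A^{d+1}d!^{1+\e}$ for some $A$ depending on $\e$. For a large integer $m$, set
\[
b=m^{-l}\chi_\e(r)\cos\big(m\theta+mr/\sqrt3\big),\qquad P_\pm=-\Delta_g\pm b .
\]
The rotation by $\pi/m$ in $\theta$ conjugates $P_+$ to $P_-$.

\begin{lemma}\label{hidden}
For every $Z\ge1$, estimate \eqref{res} holds with $\eta=C\exp(-cm^{1/(1+\e)})$.
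\end{lemma}

\begin{proof}
Separating the variable $x'$, we may assume $n=2$. Put $\lambda=(\Re z)_+^{1/2}$. Call the Fourier mode $e^{i\ell\theta}$ \emph{low} if $|\ell|\le\max\{m/4,2\gamma\lambda\}$, and \emph{high} otherwise.

\emph{Step 1: reduction.} On $5<r<15$, each mode of $(R_+-R_-)F$ solves $u''=(\ell^2/\gamma^2-z)u$. For high modes, the real part of the coefficient is at least $cm^2$. So the high modes are $O(e^{-cm}|\Im z|^{-1}\|F\|)$ on $N_2$. By duality, we may restrict to low modes on both sides.

It now suffices to show that the low part of $1_{N_2}R_+1_{N_2}$ is almost diagonal in $\ell$, since diagonal operators commute with rotations. The resolvent preserves $\ell$ modulo $m$. If $2\gamma\lambda\le m/4$, the low part is therefore exactly diagonal.

So assume $m<8\gamma\lambda$. Let $F$ be supported in $N_2$ and consist of a single mode $\ell$ with $|\ell|\le2\gamma\lambda$. Put $u=R_+F$. We must bound the other low modes of $u$ on $N_2$. Below, all modes $\ell'$ belong to $\ell+m\Z$.

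\emph{Step 2: a cluster of modes.} The vector $\mathbf e=(\sqrt3/2,-1/2)$ is orthogonal to the frequency of $b$. The reflections of the frequency plane in the $\ell$-axis and in the line $\R\mathbf e$ generate a group of order six. Let $\mathcal O$ be the orbit of $(\sqrt{\lambda^2-\ell^2},\ell)$. Its six points have arguments within $C\gamma$ of the six multiples of $\pi/3$.

At most six of the real points $(\pm\sqrt{\lambda^2-\ell'^2},\ell')$ lie within $m/3$ of $\mathcal O$. So there is $t\in[0,m/4]$ such that none has distance from $\mathcal O$ in $(t,t+m/40]$. Let $\mathcal C$ be the set of $\ell'$ whose points are within $t$ of $\mathcal O$. It has at most three elements, and $\ell$ is its only low element.

Let $\xi=(\xi_1,\ell')$ with $\ell'\in\mathcal C$ and $\xi_1^2+\ell'^2=z$. Let $\xi'=(\xi_1',\ell'')$ with $\ell''\notin\mathcal C$ and $|\xi_1'^2+\ell''^2-z|\le5$. The first components may be complex. We claim that
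\begin{equation}\label{sep}
|(\xi'-\xi)\cdot\mathbf e|\ge cm .
\end{equation}
Indeed, the component of $\xi$ orthogonal to $\mathbf e$ has size at least $\lambda/4$. If \eqref{sep} failed, $\xi'$ would therefore be within $Ccm$ of $\xi$ or of its reflection in $\R\mathbf e$. A real point with second component $\ell''$ would then be within $t+Ccm$ of $\mathcal O$. For small $c$ this contradicts the choice of $t$.

\emph{Step 3: scattering by $b$.} Work on the flat strip $|r|<3$, and call a solution of $(\Delta+z)v=0$ \emph{free}. Let $\mathsf G$ act on each Fourier mode $\ell'$ by convolution in $r$ with
\[
\frac{i e^{ik|r|}}{2k}\quad\text{if }|k|>1,\qquad -\frac{\sin k|r|}{2k}\quad\text{if }|k|\le1,
\]
where $k^2=z-\ell'^2$ and $\Im k\ge0$. It is a right inverse of $-\Delta-z$, bounded on $L^2$ of the strip uniformly in $z$, and symmetric for the bilinear pairing. So $\mathsf T=(1+b\mathsf G)^{-1}b$ is bounded and symmetric.

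For $\xi$ as in Step 2, put $\mathsf D=-i\partial_{\mathbf e}-\xi\cdot\mathbf e$ and
\[
\|v\|_*=\sum_{d\ge0}\frac{\|\mathsf D^dv\|_{L^2(|r|<1)}}{(2A)^dd!^{1+\e}} .
\]
The derivative $\partial_{\mathbf e}$ annihilates the oscillating factor of $b$, and $\mathsf D$ commutes with $\mathsf G$ on compactly supported functions. Hence multiplication by $b$ has norm at most $C/m$ for $\|\cdot\|_*$, and the Neumann series gives $\|\mathsf Te^{i\xi\cdot x}\|_*\le C$.

Let $v'$ be free on $|r|<2$ and contain only modes $-\ell''$ with $\ell''\notin\mathcal C$. A mode with $|k|>1$ is a sum of two exponentials $e^{-i\xi'\cdot x}$, each bounded in $L^2$ by a constant times the norm of the mode. A mode with $|k|\le1$ is a Cauchy integral of such exponentials over $|\xi_1'|=2$. Integrate by parts $d$ times, use \eqref{sep}, and take $d$ of size $cm^{1/(1+\e)}$. We obtain
\begin{equation}\label{decouple}
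\Big|\int v'\,\mathsf Tv\Big|\le C\eta\|v\|\|v'\|
\end{equation}
for every free $v$ with modes in $\mathcal C$, the norms being taken on $|r|<2$. The same holds with the signs of all modes reversed.

\emph{Step 4: conclusion.} Let $\Pi$ project onto the modes in $\mathcal C$. On the strip, $u_0=u+\mathsf G(bu)$ is free and $bu=\mathsf Tu_0$. The function $u_1=\Pi u_0-\mathsf G\mathsf T\Pi u_0$ solves $(P_+-z)u_1=0$ on the strip, while $\Pi u$ solves $(P_+-z)\Pi u=F$ for $|r|>1$. On $2<|r|<3$ their difference is the free solution
\[
\Pi u-u_1=(1-\Pi)\mathsf G\mathsf T\Pi u_0-\Pi\mathsf G\mathsf T(1-\Pi)u_0 .
\]
If a test function is supported in $2<|r|<3$, its image under $\mathsf G$ is free on $|r|<2$. So \eqref{decouple} and the symmetry of $\mathsf G$ and $\mathsf T$ bound this difference by $C\eta\|u\|$ in $L^2$.

Gluing $u_1$ and $\Pi u$ with a cutoff gives $\tilde u$ with $\|(P_+-z)\tilde u-F\|\le C\eta\lambda\|u\|$. Hence
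\[
\|u-\tilde u\|\le C\eta\lambda|\Im z|^{-2}\|F\|.
\]
On $N_2$ we have $\tilde u=\Pi u$, whose only low mode is $\ell$. Summing over the $O(\lambda)$ low modes finishes the proof.
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{T1}]
Starting from $(H_2)$, Proposition \ref{gain} gives $(H_j)$ for all $j\le j_*$. Apply it once more with $j=j_*$. The assumption $l+1\le s\le l+3$ means that $j_*+1\ge\max\{s,l+2\}$. So each point of $M_1$ is the centre of a pair of order $s$ with $q_1\circ\varphi-q_2\circ\psi=O(\rho^l)$.

We glue these pairs by a centre of mass construction. Choose pairs $(\varphi_\nu,\psi_\nu)$ centred on a maximal $\rho$-separated set. Choose a partition of unity $\zeta_\nu$ subordinate to the balls of radius $2\rho$, with bounded $C^2$ norms in the charts. Let $\Psi(x)$ be the point near $\psi_\nu\varphi_\nu^{-1}(x)$ that minimizes
\[
y\longmapsto\sum_\nu\zeta_\nu(x)\,|\psi_\nu^{-1}(y)-\varphi_\nu^{-1}(x)|^2 .
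\]
Write this function in one of the pairs. By Lemma \ref{compat} and \eqref{trans}, it equals
\[
\sum_\nu\zeta_\nu(x)|\tau_\nu(y)-\tau_\nu(x)|^2+O_{C^2}(\rho^s),
\]
where the $\tau_\nu$ are polynomial maps within $O(\rho^2)$ of rigid motions. The sum has a uniformly nondegenerate minimum at $y=x$. By the implicit function theorem, $\Psi$ is well defined and smooth, and $\Psi=\mathrm{id}+O_{C^1}(\rho^s)$ in the pair. Therefore
\[
|\Psi^*g_2-g_1|_{g_1}=O(\rho^s),\qquad q_1-q_2\circ\Psi=O(\rho^l).
\]

In particular $\Psi$ is a local diffeomorphism, and hence surjective. If $\Psi(x)=\Psi(x')$, alignment and Lemma \ref{rough} give $d_1(x,x')\le CL^{-2}\rho$. So both points lie in one chart, where $\Psi$ is injective, and $x=x'$.

Finally, $L^a\rho^j=\mu^{-j+3n(a+64j)\e}$, where $a$ is independent of $\e$. Renaming $\e$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
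Strongly $\delta$-close data are $(1/\delta,C\delta)$-close, so $\mu\ge|\log\delta|-C$. Apply Theorem \ref{T1} with $(s,l)=(2,1)$. The class in \cite{Lu} has bounds on the diameter and on the curvature tensor with two derivatives, and a lower volume bound. By \cite{CGT} it is contained in some $\M_4$, so there we may take $(s,l)=(4,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(1) Use the manifold of Lemma \ref{hidden}, with $U=N_0$ a small ball in $N_1$. By \cite[Proposition 3.5]{Lu}, there are distinct points $z_1,\dots,z_I\in N_1$ such that $x\mapsto(d(x,z_i))_i$ is bi-Lipschitz on $M\setminus N_2$. Mark them with the potential
\[
B=m^{-l}\sum_{i=1}^I(i+2)\,\chi_1\big(m\,d(\cdot,z_i)\big).
\]
Apply Lemmas \ref{hidden} and \ref{transfer} with $Z=\eta^{-c}$. The potentials $q_1=b+B+a$ and $q_2=-b+B+a$ satisfy \eqref{qbound} for large $m$. At least $cZ^{n/2}$ eigenvalues lie below $Z/2$. So the data are strongly $\delta$-close for some $\delta$ with $|\log\delta|\ge cm^{1/(1+\e)}$.

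Suppose that $\Psi$ is as in the theorem, with $\omega\le c_0m^{-l}$ and $c_0$ small. We show by downward induction on $i$ that $d(\Psi(z_i),z_i)\le C\sqrt{c_0}/m$. The value $q_2(\Psi(z_i))$ forces $\Psi(z_i)$ to lie in a bump of index $i'\ge i$. The case $i'>i$ is excluded, because $\Psi(z_{i'})$ lies in that bump and $\Psi$ nearly preserves distances. The estimate then follows from $\chi_1(t)\le1-t^2$ on $[-1,1]$.

By the choice of the $z_i$, the map $\Psi$ moves the origin $o$ by at most $C\sqrt{c_0}/m$. Thus $q_1(o)=m^{-l}$ and $q_2(\Psi(o))\le-m^{-l}/2$, a contradiction. Hence $\omega\ge c_0m^{-l}\ge c|\log\delta|^{-l(1+\e)}$. Renaming $\e$ proves (1).

\smallskip
(2) On the same torus, put $\sigma=c_0m^{-s}$ and
\[
g_\pm=e^{2b_\pm}dr^2+100e^{-2b_\pm}d\theta^2+|dx'|^2,\qquad b_\pm=\sigma\big(\chi_1(r-10)\pm\chi_1(r)\big)\cos m\theta .
\]
These metrics are bounded in $C^s$ and have the same volume form. Let $P_\pm$ be the Laplacians obtained by omitting the term $\chi_1(r-10)$. They are conjugate under the rotation by $\pi/m$, and $-\Delta_{g_\pm}=P_\pm+B$ with a common $B$ supported in $N_1$.

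Step 1 in the proof of Lemma \ref{hidden} applies with $\gamma=10$. It gives \eqref{res} with $\eta=e^{-cm}$ and $Z=cm^2$, for which $2\gamma\lambda\le m/4$. By Lemma \ref{transfer}, the operators $-\Delta_{g_\pm}+a$ have $(cm^n,e^{-cm})$-close data on $N_0$.

It remains to compare the lengths of the shortest noncontractible loops. For $g_+$, an $r$-circle with $\cos m\theta=-1$ has length at most $20-c\sigma$, where $c$ is independent of $c_0$.

For $g_-$, consider a noncontractible loop of length at most $20$. Its length in the flat metric is at most $20+C\sigma$. So it winds once in the $r$-direction, and $\theta$ varies along it by at most $C\sqrt\sigma\le C\sqrt{c_0}/m$. Thus $\cos m\theta$ is constant along the loop up to $C\sqrt{c_0}$. Since $\chi_1(r-10)-\chi_1(r)$ has mean zero, the loop has length at least $20-C\sqrt{c_0}\,\sigma$.

For small $c_0$, the ratio of the two shortest lengths is therefore at least $1+c\sigma$. This ratio bounds from below the bi-Lipschitz constant of every homeomorphism between the two tori. Hence $d_L\ge cm^{-s}$.
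\end{proof}

\end{document}
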